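\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\title{Rationality and the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\bK}{\mathbf K}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
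\newcommand{\bN}{\mathbf N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bJ}{\mathbf J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
We construct a smooth projective complex variety which is not rational and has the same class in the Grothendieck ring of varieties as a smooth projective rational variety. This answers a question of Lamy and Sebag. The example is a blow-up of a product of stably rational varieties.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article is concerned with how much of the birational geometry of a smooth projective variety can be read from its class in the Grothendieck ring $K_0(\Var_\C)$. This ring is generated by the classes of varieties, subject to the relations $[Y]=[Z]+[Y\setminus Z]$ for $Z\subset Y$ closed. We write $\LL$ for the class of the affine line.

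Larsen and Lunts \cite{LL03} proved that two smooth projective varieties have the same class modulo $\LL$ if and only if they are stably birational. In particular, the class detects stable rationality. Nicaise and Shinder \cite{NS19} used this fact to show that stable rationality specialises in smooth projective families. For the corresponding statement on rationality, Kontsevich and Tschinkel \cite{KT19} replaced $K_0(\Var_\C)$ by a ring built from birational types.

In dimension at most two, smooth projective varieties with equal classes are birational \cite{LiuS10}. Borisov \cite{Bor18} showed that this fails for open varieties of higher dimension; see also \cite{Kar14}. Further examples come from Cremona transformations \cite{HL18,LinS24}. Borisov and Hassett--Lai tell their varieties apart by the bases of their maximal rationally connected fibrations, an invariant which gives no information on stably rational varieties. Lamy and Sebag asked the following \cite[Section~7]{LS12}.

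\begin{question}
Can a stably rational, non-rational smooth proper variety have the same class in the Grothendieck ring as a rational smooth proper variety?
\end{question}

We show that it can.

\begin{maintheorem}
For every $r\geq0$ there exist smooth connected projective complex varieties $Y$ and $Y'$ of the same dimension such that
\[
[Y]=[Y']\quad\text{in }K_0(\Var_\C),
\]
the variety $Y'$ is rational, and $Y\times\PP^r$ is not rational.
\end{maintheorem}

Thus no invariant which is additive under cutting and pasting can characterise the rational varieties among the smooth projective ones.

Let us describe the example. From a stably free ideal in a quaternion order we construct a torus over $\C(t)$. A smooth projective model $X\to\PP^1$ of its total space is stably rational. The pull-backs of $X$ to the non-trivial subcovers of a dihedral cover $\PP^1\to\PP^1$ of degree $12$ are rational. An isomorphism between two permutation lattices of the dihedral group then gives a relation in $K_0(\Var_\C)$ in which $X$ has coefficient $2$, and we remove this coefficient by taking Hilbert squares. The outcome is that a blow-up $Y$ of $X^6\times\PP^{66}$ has the class of a blow-up of a projective space.

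Most of the article is devoted to the irrationality of $X^6\times\PP^{66+r}$. Stably rational non-rational varieties were discovered in \cite{BCTSSD85}, and there are stably rational cubic threefolds \cite{TZ26} which remain irrational after multiplication by $\PP^1$ \cite{GX26}. These results do not suffice here, since we have to allow both powers and a large projective factor. We use a Noether--Fano argument combined with Birkar's boundedness theorems. As a result, the dimension of $Y$ is very large and we do not make it explicit. We do not know the smallest dimension of an example.

Several ingredients have precedents. Stably free modules over generalised quaternion groups go back to Swan \cite{Swa62}, and the isomorphism of permutation lattices is due to Hoshi and Yamasaki \cite{HY17}. Total spaces of tori over a rational base were used in \cite{GLX26} to separate retract rationality from stable rationality. Our treatment of singularities along fibres follows Pukhlikov's work on products \cite{Puk05}, and Lemma~\ref{lem:klt} is a toric analogue of Koll\'ar's theorem on theta divisors \cite[Chapter~17]{Kol95}. The use of Hilbert squares imitates the classical proof that torsion elements of a $\lambda$-ring are nilpotent.

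\section{Preliminary results}

The ground field is $\C$ unless we pass to a generic fibre. We use the minimal model program for klt pairs with big boundary as established in \cite{BCHM10}.

\subsection{Boundaries on a function field}
Let $L$ be a finitely generated extension of $\C$. A \emph{divisor over $L$} is a prime divisor $E$ on a normal projective model of $L$. We identify it with its valuation. For a non-zero finite-dimensional $\C$-subspace $\Phi\subset L$ we put $E(\Phi)=\min_{f\in\Phi}E(f)$. The restriction of $E$ to a subfield $L'\supset\C$ is either trivial, in which case we put $\mu_E=0$, or equal to $\mu_Eb$ for a divisor $b$ over $L'$ and an integer $\mu_E\geq1$.

A \emph{b-divisor} $\bG$ is a family of rational numbers $\bG_E$, only finitely many of which are non-zero on any given model $V$. These form the \emph{trace} $\bG_V$. A rational form of top degree defines the canonical b-divisor $\bK$. A $\Q$-Cartier divisor $A$ on a model defines by pull-back a b-divisor $\overline A$, which we call nef if $A$ is nef.

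\begin{definition}
Let $0<\epsilon\leq1/2$. An \emph{$\epsilon$-boundary} on $L$ is given by a smooth projective model $V_0$, a rational number $a\in[0,1-\epsilon]$, a $\Q$-divisor $\sum a_EE$ on $V_0$ with coefficients in $[0,a]$, and an ample $\Q$-divisor $A$ on $V_0$. We put $a_E=a$ for all $E$ exceptional over $V_0$, and write
\[
\bD=\sum_Ea_EE+\overline A.
\]
For rational $s\in(0,1]$, the $\epsilon$-boundary $s\bD$ is obtained by scaling all the data.
\end{definition}

We call a model $V$ \emph{high} if it is smooth, dominates $V_0$, and the trace of $\sum a_EE$ on $V$ has simple normal crossing support. Replacing $A$ by $1/m$ times a general member of $|mA|$, we obtain an $\epsilon$-lc pair $(V,D_V)$ with $D_V$ big. The b-divisor $\bK+\bD$ is at least the pull-back of its trace on a high model.

Let $L'\subset L$ be algebraically closed in $L$. We say that $\bK+\bD$ is \emph{pseudo-effective over $L'$} if its trace is pseudo-effective on the generic fibre of a high model mapping to a model of $L'$. By the non-vanishing theorem of \cite{BCHM10}, this means that $\bK+\bD\sim_\Q\bG$ with $\bG_E\geq0$ for every $E$ which is trivial on $L'$.

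\subsection{Boundedness and positivity}
We collect the results that we need.

\begin{theorem}\label{thm:tools}
Fix $\rho\geq1$ and $\epsilon,c>0$. All varieties below are projective.
\begin{enumerate}
\item\label{t:bab} \cite{Bir21} The $\epsilon$-lc Fano varieties of dimension at most $\rho$ are bounded. There is a rational number $\tau=\tau(\rho,\epsilon)>0$ such that, if $(F,\Delta)$ is $\epsilon$-lc of dimension at most $\rho$ and $\Delta\sim_\Q-K_F$ is ample, then $(F,(1+\tau)\Delta)$ is klt.
\item\label{t:fib} \cite{Bir24} Consider $\epsilon$-lc pairs $(Z,\Delta)$ of dimension at most $\rho+1$ with a contraction $g\colon Z\to\PP^1$, such that $-K_Z$ is $g$-ample and $K_Z+\Delta$ is the pull-back of a $\Q$-divisor class of degree at most $c$. The pairs formed by $Z$ and a general fibre are bounded. Hence there is a uniform $m_0$ such that, for each $j\geq1$, the divisor $-jm_0K_Z$ is $g$-very ample and the rank and degree of $g_*\cO_Z(-jm_0K_Z)$ are bounded in terms of $\rho,\epsilon,c,j$.
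\item\label{t:adj} \cite{Bir23} There is $\delta=\delta(\rho,\epsilon)\in(0,1/2]$ with the following property. Let $(Z,\Delta)$ be $\epsilon$-lc and let $Z\to S$ be a contraction of relative dimension at most $\rho$, over which $K_Z+\Delta\sim_\Q0$ and $-K_Z$ is ample. Then the discriminant in the canonical bundle formula has coefficients at most $1-\delta$.
\item\label{t:mod} \cite{Fil20} For a generalised klt pair with rational data whose log canonical divisor is $\Q$-linearly trivial over the base of a contraction, the moduli part of the canonical bundle formula is a nef b-divisor.
\item\label{t:acc} \cite{HMX14} For lc pairs $(F,\Delta)$ of dimension at most $\rho$ with $K_F+\Delta\equiv0$ and coefficients in a given set satisfying the descending chain condition, only finitely many coefficients occur.
\item\label{t:wp} \cite{Fuj17} If $g\colon V\to S$ is a surjective morphism of smooth varieties and $(V,\Theta)$ is lc, then $g_*\cO_V(m(K_{V/S}+\Theta))$ is weakly positive for all sufficiently divisible $m$.
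\end{enumerate}
\end{theorem}

\section{A stably rational family of tori over the line}

In this section we construct the variety $X$. Let $\nu\geq2$ and let $\xi$ be a root of unity of order $6^\nu$. Consider the order
\[
\Lambda=\Z[\xi]\oplus\Z[\xi]\,\mathrm j,\qquad \mathrm j^2=-1,\quad \mathrm j\,\xi=\xi^{-1}\mathrm j,
\]
in a totally definite quaternion algebra over $\mathsf F=\Q(\xi+\xi^{-1})$, and the finite group $H=\langle\xi,\mathrm j\rangle\subset\Lambda^*$. Note that $-1\in H$.

\begin{proposition}\label{prop:lattice}
Let $R>0$. For all sufficiently large $\nu$ there is a left ideal $M\subset\Lambda$ with $M\oplus\Lambda\simeq\Lambda^2$ such that, with $N=\operatorname{Hom}_\Z(M,\Z)$,
\begin{equation}\label{eq:R}
\max_{g\in H}\,\langle gu,v\rangle>R\qquad\text{for all non-zero }u\in M,\ v\in N.
\end{equation}
\end{proposition}

\begin{proof}
Put $f=[\mathsf F:\Q]=6^{\nu-1}$. The extension $\Q(\xi)/\mathsf F$ is unramified at the finite places. Hence $\mathsf F$ has discriminant $(\sqrt3f)^f$, and $\Lambda$ is a maximal order whose completions are matrix rings.

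A non-zero left ideal is stably free if and only if its reduced norm is trivial in the narrow class group \cite[Section~35]{Rei75}. It then satisfies $M\oplus\Lambda\simeq\Lambda^2$, because stably free modules of rank at least two over a $\Z$-order are free \cite[Chapter~IV]{Bas68}. By Eichler's formula, the total mass of the ideal classes is $2^{1-f}|\zeta_{\mathsf F}(-1)|$ times the class number of $\mathsf F$. This mass is equally distributed among the narrow classes \cite{SV19}. By the functional equation, the number of stably free classes is therefore at least
\begin{equation}\label{eq:mass}
4^{-f}|\zeta_{\mathsf F}(-1)|\geq(8\pi^2)^{-f}f^{3f/2}.
\end{equation}

Suppose that $u,v$ violate \eqref{eq:R}. They define injective $\Lambda$-linear maps
\[
\Lambda\to M\to\operatorname{Hom}_\Z(\Lambda,\Z),\qquad x\mapsto xu,\qquad y\mapsto(x\mapsto\langle xy,v\rangle).
\]
In a $\Z$-basis of $\Lambda$ contained in $H$ and the dual basis, the composition has a matrix of size $4f$ with entries of absolute value at most $R$. Its determinant is at most $(4R^2f)^{2f}$ in absolute value. So the image of one of the two maps has index at most $(4R^2f)^f$.

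The Dirichlet series counting by index the $\Lambda$-sublattices of a rank one $\Lambda$-lattice is $\zeta_{\mathsf F}(2s)\zeta_{\mathsf F}(2s-1)$. By duality the same series counts the overlattices. Taking $s=5/4$, we see that at most
\[
2\,(4R^2f)^{5f/4}\zeta(5/2)^f\zeta(3/2)^f
\]
ideal classes violate \eqref{eq:R}. For large $f$ this is smaller than \eqref{eq:mass}.
\end{proof}

\begin{construction}\label{cons:X}
Let $C\to\PP^1$ be a connected Galois cover with group $H$ and nine branch points, with local monodromies $\xi$, $\mathrm j$, $(\xi\mathrm j)^{-1}$ and six times $-1$. The group $G=H/\langle\xi^6\rangle$ is dihedral of order $12$. The corresponding subcover $C_0\to\PP^1$ has branching indices $(6,2,2)$, so $C_0\simeq\PP^1$.

Let $T$ be the torus over $\C(t)$ which is split by $\C(C)$ and has character lattice $M$. Let $X$ be a smooth projective model over $\C$ of the function field of $T$, with a morphism $X\to\PP^1$. We put $d=\dim X$.
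\end{construction}

\begin{lemma}\label{lem:rational}
The variety $X\times\PP^{d-1}$ is rational. For every proper subgroup $G'\subset G$, the pull-back of $X$ to $C_0/G'$ is rational.
\end{lemma}

\begin{proof}
For any subgroup $G'\subset G$, let $H'$ be its preimage in $H$ and let $\Lambda'\subset\Lambda$ be the span of $H'$. The group $H'$ contains the group $\mu_6$ of sixth roots of unity. The $H$-lattice $\Lambda$ is induced from the rank two $\mu_6$-lattice of Eisenstein integers. Hence so is the $H'$-lattice $\Lambda'$, and $\Lambda$ is free of rank $[G:G']$ over $\Lambda'$.

The torus with character lattice $\Lambda'$ is thus a Weil restriction of a two-dimensional torus. It is rational \cite{Vos98} over the rational function field $\C(C_0/G')$. For $G'=G$, the first assertion now follows from $M\oplus\Lambda\simeq\Lambda^2$. For $G'\neq G$, the $\Lambda'$-module $M$ is stably free of rank at least two. It is therefore free, which gives the second assertion.
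\end{proof}

\begin{remark}\label{rem:six}
If $z\in\langle\xi\rangle$ has order $6^j$ with $j\geq1$, then $1-z$ is a unit. In particular, an integral affine transformation of $N_\R$ with linear part $z$ has a unique fixed point, and this point lies in $N$.

Suppose that a group $\Gamma$ surjects onto $H$ and onto a group $Q$ of order at most $e$. If $\nu$ is large in terms of $e$, then some element of $\Gamma$ is trivial in $Q$ and maps to a primitive sixth root of unity in $H$. Indeed, a suitable $e!$-th power has this property.
\end{remark}

\begin{lemma}\label{lem:klt}
Let $v\in N$ be non-zero and let $q>0$ be rational. Let $\varphi\neq0$ be a Laurent polynomial over a field of characteristic zero whose exponents $u\in M$ satisfy $q\langle gu,v\rangle\leq R/3$ for all $g\in H$. Then $q\dv\varphi$ is klt on the split torus with character lattice $M$.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. Let $\Delta$ be the Newton polytope of $\varphi$, and choose a smooth projective toric compactification on which $\Delta$ defines a nef divisor. Let $m$ be sufficiently divisible, and let $\mathcal J$ be the multiplier ideal on the torus of the pull-back of $q\dv\varphi$ by the $m$-th power map.

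By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J$ is generated by Laurent polynomials with exponents in $mq\Delta+\Delta_0$, where the polytope $\Delta_0$ does not depend on $m$. Since $\mathcal J$ is invariant under translation by the $m$-torsion, we may take generators whose exponents lie in a single class modulo $mM$. If two such exponents differ by $mu$, then $\langle gu,v\rangle\leq2R/3+O(1/m)$ for all $g$. For large $m$ this forces $u=0$ by \eqref{eq:R}. So $\mathcal J$ contains a monomial and is trivial. The power map is \'etale, and the lemma follows.
\end{proof}

\section{Towers of tori and rationally connected varieties}\label{sec:towers}

This section and the next three prove the following statement.

\begin{theorem}\label{thm:irr}
Let $k\geq1$ and $r\geq0$. If $R$ and $\nu$ are large enough in terms of $k$ and $r$, then $X^k\times\PP^r$ is not rational.
\end{theorem}

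We argue by contradiction, and fix until the end of Section~\ref{sec:irr} an identification $\C(X^k\times\PP^r)=\C(\PP^n)$. This field contains $K=\C(t_1,\dots,t_k)$, where $t_i$ comes from the $i$-th factor. Let $T_i$ be the pull-back of $T$ to $K$ by $t_i$, and let $l_i$ be the degree of $t_i$ on a general line of $\PP^n$.

For a subfield $L\subset\C(\PP^n)$ and a b-divisor $\bG$ on $L$, we put
\[
\deg\bG=\sum_Z\mu_Z\,\bG_{E_Z}\deg Z.
\]
The sum runs over the prime divisors $Z\subset\PP^n$ whose restriction $\mu_ZE_Z$ to $L$ is non-trivial. All but finitely many $E_Z$ lie on any given model of $L$, so the sum is finite. The degree vanishes on principal b-divisors and is non-negative on effective or nef ones.

\begin{definition}
An extension $L/L'$ of fields between $K$ and $\C(\PP^n)$ is
\begin{enumerate}
\item an \emph{RC layer} if $L$ is the function field of a geometrically rationally connected $L'$-variety of positive dimension;
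\item a \emph{toric layer of index $i$} if $L$ is the function field of a torsor under $T_i$ over $L'$.
\end{enumerate}
A field $L$ has \emph{type} $(I,\rho)$ if it is obtained from $K$ by a tower of layers, with exactly one toric layer of index $i$ for each $i\in I$, no other toric layer, and RC layers of total dimension $\rho$. The last step of any such tower is a \emph{top layer} of $L$. A boundary $\bD$ on $L$ is \emph{negative} if
\[
\deg(\bK+\bD)+2\sum_{i\notin I}l_i<0.
\]
\end{definition}

The field $K$ is algebraically closed in every field of a tower. So the absolute Galois group of such a field surjects onto $H^k$.

Let $L/L'$ be a toric layer and let $\bD$ be a boundary on $L$. The Picard group of the torsor is torsion. For $m$ sufficiently divisible we can therefore choose $f\in L$ whose divisor on the torsor is the trace of $m\bD$. Put
\begin{equation}\label{eq:Phi}
q=1/m,\qquad\Phi=f\cdot H^0(V_0,mA).
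\end{equation}
Then $\Phi$ consists of regular functions on the torsor, and $qE(\Phi)=a_E$ for every prime divisor $E$ of the torsor. The b-divisor with coefficients $-qE(\Phi)$ is $\Q$-linearly equivalent to $\overline A$.

Over a splitting field, the elements of $\Phi$ are Laurent polynomials. Their exponents form a finite $H$-stable set $U\subset M$, and $U\neq\{0\}$ because $A$ is big. So
\[
\|w\|=q\max_{u\in U}\,\langle u,w\rangle
\]
is an $H$-invariant norm on $N_\R$.

\begin{definition}
The \emph{height} of $\bD$ on the toric layer $L/L'$ is the minimum of $\|v\|$ over the non-zero $v\in N$.
\end{definition}

\begin{remark}\label{rem:height}
For $v$ primitive, $2\|v\|$ is $q$ times the number of zeros of a general member of $\Phi$ on a general orbit of the one-parameter subgroup $v$. It follows that the heights of a fixed boundary on all toric layers have a common denominator.
\end{remark}

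\section{Descent along a rationally connected layer}

In this section we push a negative boundary down an RC layer, and show how to exchange this layer with a toric layer below it.

\begin{proposition}\label{prop:RC}
Given $\rho,\epsilon,c'$, there is $c''$ such that the following holds for $R$ and $\nu$ large. Let $L/L'$ be an RC top layer of dimension at most $\rho$. Let $\bD$ be a negative $\epsilon$-boundary on $L$ such that $\bK+\bD$ has Kodaira dimension zero on the generic fibre. Then there is a negative $\delta(\rho,\epsilon)$-boundary $\bD'$ on $L'$ with these properties.
\begin{enumerate}
\item If $L'/L''$ is an RC layer and $\bK+\bD'$ is not pseudo-effective over $L''$, then $\bK+\bD$ is not pseudo-effective over $L''$.
\item If $\bD'$ has height at most $c'$ on a toric top layer $L'/L''$, then $\bD$ has height at most $c''$ on some toric top layer of $L$.
\end{enumerate}
\end{proposition}

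\subsection{The boundary on the base}

\begin{construction}\label{cons:Z}
Choose $\bG\sim_\Q\bK+\bD$ with $\bG_E\geq0$ for all $E$ trivial on $L'$. For a divisor $b$ over $L'$ put
\[
\bN_b=\inf\{\bG_E/\mu_E\mid E\text{ lies over }b\}.
\]
Let $V'$ be any smooth projective model of $L'$, and let $V$ be a high model of $L$ mapping to $V'$. Let $Z\to V'$ be the ample model of $K_V+(1+\eta)D_V$ over $V'$, for $0<\eta\ll1$. By \cite{BCHM10}, it does not depend on $\eta$ and it is a weak log canonical model of $(V,D_V)$ over $V'$. Thus $(Z,D_Z)$ is $\epsilon$-lc, we have $\bG\geq\overline{\bG_Z}$, and $\bG_Z$ is semiample over $V'$.

The divisor $\bG_Z$ defines a contraction $Z\to S$, with $S\to V'$ birational. It is the pull-back of a divisor on $S$ which is ample over $V'$, and $-K_Z$ is ample over $S$. Every prime divisor of $S$ is dominated by a prime divisor of $Z$, so this divisor on $S$ is $\bN_S$. In particular $\bN$ is a b-divisor, and by its definition
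\[
\deg\bN\leq\deg(\bK+\bD).
\]

Apply the canonical bundle formula to $Z\to S$, viewing $\overline A$ as the nef part of a generalised pair. The moduli b-divisor $\bJ$ is nef by Theorem~\ref{thm:tools}\eqref{t:mod}. It does not depend on $V'$ and $V$, since the crepant sub-boundaries given by two choices differ by a pull-back from a model of $L'$. The discriminant on $S$ is effective, and it is at most the discriminant of the ordinary pair $(Z,D_Z)$. As $V'$ is arbitrary, Theorem~\ref{thm:tools}\eqref{t:adj} gives
\[
\bN=\bK+\bB+\bJ,\qquad0\leq\bB_b\leq1-\delta\quad\text{for all }b.
\]

We may assume that $\delta$ is rational. Take a smooth model $V'_0$ of $L'$ on which $\bJ$ descends and which contains all the divisors induced by prime divisors of $\PP^n$. Define $\bD'$ by the divisor $\bB_{V'_0}$, the number $a=1-\delta$, and the sum of $\bJ_{V'_0}$ and a small ample divisor. Then $\bD'$ is negative, and $\bK+\bD'-\bN$ is $\Q$-linearly equivalent to an effective b-divisor.
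\end{construction}

\begin{proof}[Proof of Proposition~\ref{prop:RC}(1)]
Suppose that $\dv f+m\bG$ is non-negative at all divisors trivial on $L''$. Then $f\in L'$, because the Kodaira dimension over $L'$ is zero. So $\dv f+m\bN$ is non-negative at all divisors over $L'$ which are trivial on $L''$. Hence $\bK+\bD'$ is pseudo-effective over $L''$.
\end{proof}

\subsection{Fano fibrations of small height over a torus}
Assume that $\bD'$ has height at most $c'$ on a toric top layer $L'/L''$, attained at $v\in N$. Put
\[
|u|=\max_{w\in Hv}\langle u,w\rangle\qquad(u\in M_\R).
\]
This is an $H$-invariant norm, and it exceeds $R$ on $M\setminus\{0\}$. In this subsection, \emph{bounded} means bounded in terms of $\rho,\epsilon,c'$ only.

In Construction~\ref{cons:Z}, take for the generic fibre of $V'$ over $L''$ a smooth projective equivariant compactification $\overline T$ of the torsor whose fan contains the rays in $Hv$ (see \cite{CTHS05}). We pass to the generic fibres over $L''$ and extend scalars to an algebraic closure $\Bbbk$ of $L''$. We obtain $g\colon Z\to\overline T$, whose generic fibre $F$ is an $\epsilon$-lc Fano variety. We write $T^\circ$ for the open orbit and $\partial=\sum\partial_w$ for the toric boundary.

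Let $P_0$ be the toric divisor whose coefficient at $\partial_w$ is the norm $\|w\|$ defined by $\bD'$. The coefficients of $\bD'$ along $\partial$ are smaller than $1$. So $P_0-\bN_{\overline T}$ is $\Q$-linearly equivalent to an effective divisor. The negativity lemma for $S\to\overline T$ gives
\begin{equation}\label{eq:P0}
g^*P_0\sim_\Q K_Z+D_Z+(\text{an effective vertical divisor}).
\end{equation}

For $w\in Hv$, let $\gamma\simeq\PP^1$ be the closure of a general orbit of $w$. It is a general fibre of a proper fibration of an open subset of $\overline T$, and $P_0\cdot\gamma\leq2c'$. So Theorem~\ref{thm:tools}\eqref{t:fib} applies to $g^{-1}(\gamma)\to\gamma$. We choose a bounded $m_0$ as in that statement, such that moreover the section ring of $-m_0K_F$ is generated in degree one with quadratic relations. The sheaves
\[
\cV_j=g_*\cO_Z(-jm_0K_Z),\qquad j=1,2,
\]
have bounded rank and bounded degree on each such $\gamma$.

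For $u\in M_\R$, we call a section of $\cV_j$ over $T^\circ$ \emph{$(c,u)$-small} if its order of pole along $\partial_w$ is at most $c+\langle u,w\rangle$ for every $w\in Hv$.

\begin{lemma}\label{lem:generate}
There is a bounded $c_1$ such that the $(c_1,u)$-small sections, for varying $u$, span the generic fibre of $\cV_1$.
\end{lemma}

\begin{proof}
Fix a very ample effective toric divisor $P_1$. The pair $(F,(1+\tau)D_F)$ is klt by Theorem~\ref{thm:tools}\eqref{t:bab}, and its log canonical divisor is ample. We apply Theorem~\ref{thm:tools}\eqref{t:wp} on a log resolution of $Z$, keeping only the horizontal part of the boundary. It follows that the stable base locus of
\[
K_Z+g^*\partial+(1+\tau)D_Z+\eta\,g^*P_1
\]
is vertical for every rational $\eta>0$. By \eqref{eq:P0}, the same holds for $-K_Z+g^*P_2$, where $P_2=\tau^{-1}((1+\tau)P_0+\partial+\eta P_1)$. For small $\eta$, the coefficients of $P_2$ at the rays in $Hv$ are bounded. With $P_3=(m_0+1)P_2$ we get
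\[
-m_0K_Z+g^*P_3\sim_\Q K_Z+\Xi,
\]
where $\Xi$ is effective and klt on the generic fibre.

Let $m$ be sufficiently divisible. Let $g_m\colon Z_m\to\overline T$ be the normalised base change by the $m$-th power map of $\overline T$, and let $\pi\colon Z_m\to Z$ be the projection. The ramification divisor of $\pi$ is at most $\pi^*g^*\partial$. Hence the Weil divisor
\[
\Gamma=\pi^*\bigl(-m_0K_Z+g^*(P_3+\partial)\bigr)
\]
is $\Q$-linearly equivalent to $K_{Z_m}+\Xi_m$, with $\Xi_m$ effective and klt on the generic fibre. On a log resolution $p\colon W\to Z_m$, the divisor
\[
\Gamma'=\lceil p^*\Gamma+K_W-p^*(K_{Z_m}+\Xi_m)\rceil
\]
is $\Q$-linearly equivalent to the sum of $K_W$ and a klt boundary. The direct image of $\cO_W(\Gamma')$ on $\overline T$ is a subsheaf of full rank in $g_{m*}\cO(\Gamma)$. By Koll\'ar's vanishing theorem \cite[Chapter~10]{Kol95} and Castelnuovo--Mumford regularity, it becomes globally generated after twisting by $dP_1$, where $d=\dim\overline T+1$.

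Decompose the sections of $\Gamma+d\,g_m^*P_1$ into eigenvectors for the $m$-torsion of the torus. These have the form $x^u\sigma$, with $u\in\frac1mM$ and $\sigma$ a section of $\cV_1$ over $T^\circ$. The poles of $\sigma$ are bounded by $\lceil\dv x^u+P_3+\partial+(d/m)P_1\rceil$. Taking $m$ large proves the lemma.
\end{proof}

\begin{lemma}\label{lem:constant}
There is a bounded integer $c_2$ such that, for $R$ and $\nu$ large, any $\Bbbk$-basis of the space $\mathcal S$ of $(c_2,0)$-small sections of $\cV_1$ is a basis of $\cV_1$ in codimension one on $T^\circ$. In such a basis, the equations of $F$ can be chosen with coefficients in $\Bbbk$.
\end{lemma}

\begin{proof}
Trivialise $\det\cV_j$ over $T^\circ$, so that $\det\cV_j=\cO(\sum e_w\partial_w)$. For $w\in Hv$, the sum $e_w+e_{-w}$ is the degree of $\cV_j$ on $\gamma$, so it is bounded. Take a basis of the generic fibre of $\cV_j$ consisting of $(c,u_\alpha)$-small sections, with $c$ bounded. Its determinant is a Laurent polynomial. Each of its exponents $y$ satisfies
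\[
\Bigl\langle y+\sum u_\alpha,\,w\Bigr\rangle\geq-e_w-c\operatorname{rk}\cV_j\qquad(w\in Hv).
\]
Using both $w$ and $-w$, we obtain:
\begin{itemize}
\item[$(*)$] the vectors $y+\sum u_\alpha$, for all such bases and all their exponents $y$, lie at bounded distance from each other for the norm $|\cdot|$.
\end{itemize}

Let $\sigma\neq0$ be a $(c_1,u)$-small section of $\cV_1$. For $0\leq\alpha\leq\operatorname{rk}\cV_1$, choose $z_\alpha\in\langle\xi\rangle$ of order $6^\alpha$. Some Galois conjugate $\sigma_\alpha$ of $\sigma$ over $L''$ is $(c_1,z_\alpha u)$-small. The $\sigma_\alpha$ are linearly dependent on the generic fibre. By Lemma~\ref{lem:generate}, we can extend a maximal independent subfamily to a basis of small sections. Replacing a suitable $\sigma_\alpha$ by a suitable $\sigma_\beta$, with $\beta\neq\alpha$, gives a second basis.

By $(*)$, the vector $(z_\alpha-z_\beta)u$ is at bounded distance from $M$. The element $z_\alpha-z_\beta$ is a unit by Remark~\ref{rem:six}, and its inverse is a sum of a bounded number of elements of $H$. So $u$ is at bounded distance from $M$. After multiplication by a monomial, $\sigma$ is therefore $(c_2,0)$-small for a bounded $c_2$. Thus $\mathcal S$ spans the generic fibre of $\cV_1$, and the products of two elements of $\mathcal S$ span that of $\cV_2$.

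Now apply $(*)$ with all $u_\alpha=0$ and $R$ large. All non-zero determinants formed from elements of $\mathcal S$ are constant multiples of one monomial. The same holds in $\cV_2$ for the determinants formed from products of two elements of $\mathcal S$. Both assertions follow by Cramer's rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RC}(2)]
The space $\mathcal S$ is stable under the Galois group of $L''$. By Lemma~\ref{lem:constant}, $F$ is therefore the base change of a Fano variety $F_0$ over $L''$. Over the points of codimension at most one of $T^\circ$, the divisor $-m_0K_Z$ is relatively very ample, since every prime divisor of $T^\circ$ meets one of the curves $\gamma$. So $Z$ coincides with $T^\circ\times F_0$ over these points. In particular $L''(F_0)/L''$ is an RC layer, and $L/L''(F_0)$ is a toric top layer.

Let $\widetilde\gamma\subset Z$ be the closure of the product of a general orbit of $v$ and a general point $y\in F_0$. It is a section over $\gamma$, and it defines a line bundle quotient of $\cV_1|_\gamma$ of degree $-m_0K_Z\cdot\widetilde\gamma$. The elements of $\mathcal S$ vanishing at $y$ generically span the kernel, and each has at most $2c_2$ poles on $\gamma$. Hence
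\[
-m_0K_Z\cdot\widetilde\gamma\leq\deg(\cV_1|_\gamma)+2c_2\operatorname{rk}\cV_1.
\]
By \eqref{eq:P0}, the number $D_Z\cdot\widetilde\gamma$ is bounded. By Remark~\ref{rem:height}, it is at least twice the height of $\bD$ on $L/L''(F_0)$.
\end{proof}

\section{Descent along a toric layer}

We now prove the counterpart of Proposition~\ref{prop:RC} for toric layers.

\begin{proposition}\label{prop:toric}
Given $\rho$ and $c'$, there is $h_0\geq1$ such that the following holds for each $h\geq h_0$, provided that $R$ and $\nu$ are large in terms of $\rho,c',h$. Let $L$ have type $(I,\rho)$. Let $\bD$ be a negative boundary on $L$ with $a\leq1/4$, which has height $h$ on a toric top layer $L/L'$. Then there is a negative $\frac12$-boundary $\bD'$ on $L'$ with these properties.
\begin{enumerate}
\item If $\bK+\bD'$ is not pseudo-effective over the base of some RC top layer of $L'$, then $\bK+\bD$ is not pseudo-effective over the base of some RC top layer of $L$.
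\item If $\bD'$ has height at most $c'$ on some toric top layer of $L'$, then $\bD$ has height at most $c'$ on some toric top layer of $L$.
\end{enumerate}
\end{proposition}

\subsection{The boundary on the base}
Let $i$ be the index of $L/L'$, and let $q,\Phi$ be as in \eqref{eq:Phi}. Over the splitting field $\widetilde L'$ of $T_i$ we trivialise the torsor and write $x^u$ for the monomials. For $u\in U$, let $\Phi_u\subset\widetilde L'$ be the space of coefficients of $x^u$ in the elements of $\Phi$.

A valuation $b$ of $\widetilde L'$ and a vector $w\in N_\R$ define the \emph{Gauss valuation}
\[
(b,w)\Bigl(\sum f_ux^u\Bigr)=\min_u\bigl(b(f_u)+\langle u,w\rangle\bigr).
\]
We put
\[
\psi(b)=\max_{w\in N_\R}\,(b,w)(\Phi),\qquad\chi_b(w)=q\bigl(\psi(b)-(b,w)(\Phi)\bigr).
\]
The function $\chi_b$ is convex and non-negative, and its zero set is non-empty and compact. If $b$ is trivial, then $\chi_b(w)=\|w\|$.

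By linear programming duality, $\psi(b)$ is the minimum of $\sum p_ub(\Phi_u)$ over the vertices $p$ of the polytope
\[
\Bigl\{p_u\geq0,\ \sum p_u=1,\ \sum p_uu=0\Bigr\}.
\]
So a multiple of $\psi(b)$ is the value of $b$ on a Galois-stable finite-dimensional subspace of $\widetilde L'$, spanned by products of coefficients. Taking norms, we see that $\bJ_b=-q\psi(b)$ defines a nef b-divisor $\bJ$ on $L'$.

Let $\omega'$ be a top form on $L'$, and let $\omega$ be its product with the invariant volume form of the torsor. Let $E$ be a divisor over $L$, with restriction $\mu b$ to $L'$, where $\mu=\mu_E$ may be zero. Extend it to $L\widetilde L'$ and define $w\in N_\Q$ by $E(x^u)=\langle u,w\rangle$. We put
\begin{gather*}
\lambda(E)=\operatorname{ord}_E\omega+1-\mu(\operatorname{ord}_b\omega'+1)\in\Z,\\
\chi(E)=\chi_{\mu b}(w),\qquad\kappa(E)=q\bigl(E(\Phi)-(\mu b,w)(\Phi)\bigr).
\end{gather*}

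\begin{lemma}\label{lem:local}
If $R\geq6h$, then $0\leq\kappa(E)\leq\lambda(E)/2$. Moreover, $\lambda(E)=0$ if and only if $E$ is induced by the Gauss valuation $(\mu b,w)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:klt}, the divisor $2q\dv\varphi$ is klt for every non-zero Laurent polynomial $\varphi$ with exponents in $U$.

Suppose that $\mu>0$. The numbers in the statement scale with the valuation and are otherwise unchanged by a finite extension of $\widetilde L'$. After such an extension and a change of trivialisation we have $w=0$. Then $E$ has a centre on the split torus over the valuation ring of $b$, and $\lambda(E)$ is its log discrepancy with respect to the special fibre. This fibre is smooth, so $\lambda(E)$ vanishes only if $E$ is proportional to its valuation. A general element of $\Phi$, divided by a suitable power of a uniformiser, has non-zero reduction and has order $\kappa(E)/q$ at $E$. Inversion of adjunction gives $2\kappa(E)\leq\lambda(E)$.

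If $\mu=0$ and $w\neq0$, the same argument applies to the toric divisor given by $w$. If $\mu=0$ and $w=0$, then $E$ has a centre on the torus, $\lambda(E)$ is its log discrepancy, and Lemma~\ref{lem:klt} applies directly.
\end{proof}

For a divisor $b$ over $L'$ which is trivial on $K$, put
\[
\theta_b=\min\Bigl(\tfrac12,\ \inf\{\chi(E)+a_E\mid E\text{ over }b,\ \mu_E=1,\ \lambda(E)=0\}\Bigr).
\]
For the other divisors put $\theta_b=0$. On a given model, $\theta_b=0$ for almost all $b$, as one sees from the Gauss valuations $(b,0)$. Define
\[
\bG_E=\operatorname{ord}_E\omega+a_E-qE(\Phi),\qquad\bN_b=\operatorname{ord}_b\omega'+\theta_b+\bJ_b.
\]
Then $\bG\sim_\Q\bK+\bD$, and
\begin{equation}\label{eq:diff}
\bG_E-\mu\bN_b=\lambda(E)-\kappa(E)+\chi(E)+a_E+\mu-1-\mu\theta_b.
\end{equation}

\begin{lemma}\label{lem:degree}
We have $\deg\bG\geq\deg\bN+2l_i$.
\end{lemma}

\begin{proof}
We first check with Lemma~\ref{lem:local} that \eqref{eq:diff} is non-negative.

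Let $\mu=0$. If $w\neq0$, then $w\in N$ and $\chi(E)\geq h\geq1$. If $E$ is a prime divisor of the torsor, then $\lambda(E)=1$ and $\kappa(E)=a_E$. In the remaining case $\lambda(E)\geq2$, so $\lambda(E)-\kappa(E)\geq1$.

Let $\mu=1$. If $\lambda(E)\geq1$, then $\lambda(E)-\kappa(E)\geq1/2\geq\theta_b$. If $\lambda(E)=0$, then $\chi(E)+a_E\geq\theta_b$. Finally, if $\mu\geq2$, then $\mu-1\geq\mu\theta_b$.

Now let $Z\subset\PP^n$ be a component of multiplicity one of the fibre of $t_i$ over a branch point of $C\to\PP^1$. It induces a divisor $E$ over $L$ with $\mu_E=1$ and $\theta_b=0$, which is ramified in $L\widetilde L'$. Let $g\neq1$ lie in its inertia group. Choose $y=fx^u$ with $f\in\widetilde L'$, $u\neq0$ and $E(y)=0$. Then $E(gy-y)>0$, while $gu\neq u$. So $E$ is not a Gauss valuation, and \eqref{eq:diff} is at least $1/2$.

By the Riemann--Hurwitz formula on a general line, these components $Z$ have total degree at least $9l_i-2(2l_i-2)\geq4l_i$. Summing \eqref{eq:diff} over the prime divisors of $\PP^n$ gives the result.
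\end{proof}

Take a smooth model $V'_0$ of $L'$ on which $\bJ$ descends and which contains all the divisors induced by prime divisors of $\PP^n$. Define $\bD'$ by the divisor $\sum\theta_bb$ on $V'_0$, the number $a=1/2$, and the sum of $\bJ_{V'_0}$ and a small ample divisor. Its coefficient at any $b$ is at least $\theta_b$. Since $L'$ has type $(I\setminus\{i\},\rho)$, Lemma~\ref{lem:degree} shows that $\bD'$ is negative.

\subsection{Untwisting the torsor}
Let $L'/L''$ be a layer and let $\Bbbk$ be an algebraic closure of $L''$. Let $F$ be a normal projective model of $L'$ over $L''$. We trivialise the torsor over $\Bbbk(F)$, and use the notation above for the prime divisors of $F_\Bbbk$.

\begin{lemma}\label{lem:peak}
Let $\gamma$ be a general member of a covering family of curves on $F_\Bbbk$, whose general member avoids any given subset of codimension two. Suppose that $h>4\,\bJ_F\cdot\gamma+1$. If $b$ is a prime divisor meeting $\gamma$, then at most one $w\in N$ satisfies $\chi_b(w)\leq1/2$.

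If moreover $\theta_b<1/2$, then such a vector $w_b$ exists, and the Gauss valuation $E_b=(b,w_b)$ satisfies $\chi(E_b)+a_{E_b}=\theta_b$.
\end{lemma}

\begin{proof}
For each prime divisor $b'$ of $F_\Bbbk$ choose a zero $w^*_{b'}$ of $\chi_{b'}$. For $u\in U$ put
\[
e_{b',u}=q\bigl(b'(\Phi_u)+\langle u,w^*_{b'}\rangle-\psi(b')\bigr)\geq0.
\]
Principal divisors have degree zero on $\gamma$, so $\sum_{b'}(b'\cdot\gamma)\,b'(\Phi_u)\leq0$. Since $U=-U$, we obtain
\[
\sum_{b'}(b'\cdot\gamma)(e_{b',u}+e_{b',-u})\leq2\,\bJ_F\cdot\gamma.
\]
Hence $e_{b,u}\leq2\,\bJ_F\cdot\gamma$ for all $u$, and
\[
\chi_b(w)\geq\|w-w_b^*\|-2\,\bJ_F\cdot\gamma.
\]
Distinct points of $N$ are at distance at least $h$, which gives the first assertion. The divisors occurring in the definition of $\theta_b$ are induced by Gauss valuations $(b,w)$ with $w\in N$. This gives the second.
\end{proof}

The valuations $E_b$ do not depend on the trivialisation, and the Galois group of $L''$ permutes them. For almost all $b$ we have $\chi_b=\|\cdot\|$ and $w_b=0$.

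\begin{proof}[Proof of Proposition~\ref{prop:toric}(1)]
Let $L'/L''$ be the given layer. We run a minimal model program for $\bK+\bD'$ over $L''$ and replace $L''$ by the function field of the base of the resulting Mori fibre space. Then $L'/L''$ is still a top layer. It has a model $F$ which is a $\frac12$-lc Fano variety, with $-(K_F+D'_F)$ ample.

By Theorem~\ref{thm:tools}\eqref{t:bab}, there is a general complete intersection curve $\gamma\subset F_\Bbbk$ with
\[
\Bigl(\sum\theta_bb+\bJ_F\Bigr)\cdot\gamma\leq D'_F\cdot\gamma<-K_F\cdot\gamma\leq c_0,
\]
where $c_0$ depends only on $\rho$. We take $h_0>4c_0+1$.

We claim that $\theta_b<1/2$ for every prime divisor $b$ of $F_\Bbbk$. At most $2c_0$ of them have $\theta_b=1/2$. By Remark~\ref{rem:six}, some element of the Galois group fixes all of these and acts on $N$ as a primitive sixth root of unity. For such a $b$, it acts on the Gauss valuations $(b,w)$ by an integral affine transformation which preserves $\chi_b$. The unique fixed point is integral, and by convexity it is a zero of $\chi_b$. So $\theta_b\leq a\leq1/4$, which proves the claim.

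Lemma~\ref{lem:peak} now defines $w_b$ for all $b$. The class of $\sum w_b\otimes b$ in $N\otimes\operatorname{Cl}(F_\Bbbk)$ does not depend on the trivialisation and is Galois-invariant. In a bounded family of klt Fano varieties the class groups are finitely generated and fall into finitely many isomorphism types, as one sees on a resolution of the family. So the Galois group acts on $\operatorname{Cl}(F_\Bbbk)$ through a group whose order is bounded in terms of $\rho$. By Remark~\ref{rem:six}, every invariant element of $N\otimes\operatorname{Cl}(F_\Bbbk)$ is zero.

We can therefore choose the trivialisation so that all $w_b$ vanish. The monomials $x^u$ are then determined up to $\Bbbk^*$. Hence the graded algebra $\Bbbk[M]$ which they span is Galois-stable. It descends to the coordinate ring of a torsor under $T_i$ over $L''$, with function field $L^\natural\subset L$. We have $L=L^\natural(F)$, so $L/L^\natural$ is an RC top layer.

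We compute the trace of $\bG$ on $F_{\Bbbk(M)}$. A prime divisor which does not come from $F_\Bbbk$ is a prime divisor of the torus over $\Bbbk(F)$, and its coefficient is zero. The divisor coming from $b\subset F_\Bbbk$ is $E_b$, and its coefficient is $\bN_b$ by \eqref{eq:diff}. So the trace of $\bG$ has degree $\bN_F\cdot\gamma<0$ on $\gamma$. Hence $\bK+\bD$ is not pseudo-effective over $L^\natural$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:toric}(2)]
Let $L'/L''$ be the given layer, of index $j\neq i$, and let the height of $\bD'$ be attained at $v$. Let $F$ be a smooth projective equivariant compactification of the torsor whose fan contains the rays in $Hv$. Let $F^\circ$ be its open orbit over $\Bbbk$. The closure $\gamma$ of a general orbit of an element of $Hv$ satisfies
\begin{equation}\label{eq:gamma}
\Bigl(\sum_{b\subset F^\circ}\theta_bb+\bJ_F\Bigr)\cdot\gamma\leq2c',
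\end{equation}
and every prime divisor of $F^\circ$ meets one of these curves. We take $h_0>8c'+1$.

The union of the $b\subset F^\circ$ with $\theta_b=1/2$ is Galois-stable. If it is not empty, its Newton polytope has width greater than $R$ in the direction $v$, by \eqref{eq:R}. This contradicts \eqref{eq:gamma} when $R\geq4c'$. So Lemma~\ref{lem:peak} defines $w_b$ for all $b\subset F^\circ$.

Since $F^\circ$ is factorial, there are trivialisations for which all these $w_b$ vanish. Up to constants, they form a principal homogeneous space under the lattice $\operatorname{Hom}(T_{j,\Bbbk},T_{i,\Bbbk})$. The Galois group acts on this space through a finite group of affine transformations. Such a group contains no translation other than the identity, so the action factors through $H\times H$. The normal subgroup $\mu_6$ of the factor acting on $T_i$ has exactly one fixed point, as in Remark~\ref{rem:six}. This point is fixed by the whole group, and we use the corresponding trivialisation.

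As before, it gives a subfield $L^\natural\subset L$ such that $L^\natural/L''$ is a toric layer of index $i$. Now $L/L^\natural$ is a toric top layer of index $j$.

The Galois elements mapping to $\mu_6\times\{1\}$ fix each boundary divisor $b$ of $F_\Bbbk$ and the Gauss valuation $(b,0)$. By convexity, $\chi_b(0)=0$ for these $b$. Consider the trace of $\bG-\bK$ on $F_{\Bbbk(M)}$, and remove the terms $a_EE$ supported on the boundary. What remains is $\sum_{b\subset F^\circ}\theta_bb+\bJ_F$. By \eqref{eq:gamma} and Remark~\ref{rem:height}, the height of $\bD$ on $L/L^\natural$ is at most $c'$.
\end{proof}

\section{$X^k\times\PP^r$ is not rational}\label{sec:irr}

We keep the notation of Section~\ref{sec:towers} and combine the two descent statements.

\begin{proposition}\label{prop:top}
Given $I$, $\rho$ and $\epsilon$, there is $c$ such that the following holds for $R$ and $\nu$ large. Let $\bD$ be a negative $\epsilon$-boundary on a field $L$ of type $(I,\rho)$. Then
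\begin{enumerate}
\item[(a)] $L$ has an RC top layer $L/L'$ such that $\bK+\bD$ is not pseudo-effective over $L'$, or
\item[(b)] $L$ has a toric top layer on which $\bD$ has height at most $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|I|+\rho$. If $L=K$, then $\bK$ is at least the pull-back of the canonical divisor of $(\PP^1)^k$. So $\deg\bK\geq-2\sum l_i$, and there is no negative boundary.

For the inductive step, let $c'$ be a constant that works for all smaller types, both for $\frac12$-boundaries and for $\delta(\rho,\epsilon)$-boundaries. Let $c''$ and $h_0$ be given by Propositions~\ref{prop:RC} and~\ref{prop:toric}. Choose an integer $h>\max(c',c'',h_0)$ and put $c=4h$. None of these constants depends on $R$ or $\nu$.

Suppose that (a) and (b) both fail. We attach a rational \emph{value} to each top layer $L/L'$. For an RC layer, it is the smallest $s$ such that $\bK+s\bD$ is pseudo-effective over $L'$; this lies in $(0,1]$. For a toric layer, it is the number $s$ such that $s\bD$ has height $h$; this lies in $(0,1/4)$.

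Consider an RC layer of value $s$. On its generic fibre, $\bK+s\bD$ has a good minimal model and is not big. So the fibres of its Iitaka fibration are positive-dimensional klt pairs $(F,sD_F)$, with $K_F+sD_F\equiv0$ and $D_F$ big. In particular they are rationally connected. The coefficients of $D_F$ lie in a finite set which depends only on $\bD$. By Theorem~\ref{thm:tools}\eqref{t:acc}, the values of the RC layers satisfy the ascending chain condition. So do those of the toric layers, by Remark~\ref{rem:height}. Hence there is a top layer $L/L'$ of maximal value $s$. The boundary $s\bD$ is negative.

Suppose that $L/L'$ is an RC layer. We replace $L'$ by the function field of the base of the Iitaka fibration, and apply Proposition~\ref{prop:RC} to $s\bD$. We obtain a negative boundary $\bD'$ on $L'$, to which the induction hypothesis applies. If (a) holds for $\bD'$ and a layer $L'/L''$, then $L/L''$ is an RC top layer by \cite{GHS03}, and its value exceeds $s$. If (b) holds for $\bD'$, then $s\bD$ has height at most $c''<h$ on a toric top layer, whose value again exceeds $s$.

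Suppose that $L/L'$ is a toric layer. Then Proposition~\ref{prop:toric} applies to $s\bD$. The induction hypothesis gives either an RC top layer of value greater than $s$, or a toric top layer on which $s\bD$ has height at most $c'<h$.

Every case contradicts the maximality of $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
The field $L=\C(\PP^n)$ has type $(\{1,\dots,k\},r)$. Let $\bD$ be the boundary with $V_0=\PP^n$, $a=0$ and $A$ equal to $r+1$ times a hyperplane. It is negative, since $\deg(\bK+\bD)=r-n$.

On a smooth projective variety of dimension at most $r$, the sum of the canonical divisor and $r+1$ times a big and nef Cartier divisor is pseudo-effective. So alternative (a) of Proposition~\ref{prop:top} does not occur.

On the geometric generic fibre of a toric layer, the hyperplanes cut out a moving linear system. Its Newton polytope is a lattice polytope which is not a point and is $H$-invariant up to translation. By \eqref{eq:R}, it has width greater than $R$ in every direction $v\in N\setminus\{0\}$. So $\bD$ has height greater than $R/2$, and alternative (b) does not occur for $R\geq2c$. This is a contradiction.
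\end{proof}

\section{A relation in the Grothendieck ring}

Let $\cB_n\subset K_0(\Var_\C)$ be the subgroup generated by the differences $[W]-[W']$ of birational smooth projective $n$-folds. The aim of this section is the following proposition.

\begin{proposition}\label{prop:K0}
For $n=6d+66$ we have $[X^6\times\PP^{66}]-[\PP^n]\in\cB_n$.
\end{proposition}

Let $G_2$ be a Sylow $2$-subgroup of the dihedral group $G$, and let $G_3$ be its subgroup of order $3$. Let $I_1,I_2,I_3$ be the subgroups of order two of $G_2$, and put $J_\alpha=G_3I_\alpha$. Consider the two $G$-sets of cardinality $24$
\begin{align*}
\Sigma&=G\sqcup G/G_2\sqcup G/G_2\sqcup G/J_1\sqcup G/J_2\sqcup G/J_3,\\
\Sigma'&=G/I_1\sqcup G/I_2\sqcup G/I_3\sqcup G/G_3\sqcup G/G\sqcup G/G.
\end{align*}
Hoshi and Yamasaki \cite[Section~6]{HY17} showed that the permutation lattices $\Z[\Sigma]$ and $\Z[\Sigma']$ are isomorphic. In the Burnside ring of $G$ we have
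\[
\beta:=[\Sigma]-[\Sigma']=\bigl([G/G_2]-1\bigr)\bigl([G/G_3]+2-[G/J_1]-[G/J_2]-[G/J_3]\bigr).
\]
Recall that an element of the Burnside ring is determined by its \emph{marks}, the numbers of fixed points of the subgroups of $G$. The second factor has non-zero marks only at $G$ and at the conjugates of $G_2$. The first has mark zero at $G_2$. So $\beta$ has mark $-2$ at $G$ and mark zero at all proper subgroups.

Let $C_\Sigma=(C_0\times\Sigma)/G$. Let $X_\Sigma$ be the resolution of $X\times_{\PP^1}C_\Sigma$ given by a resolution functor which commutes with \'etale morphisms. Define $X_{\Sigma'}$ in the same way.

\begin{lemma}\label{lem:relation}
We have
\[
\LL\,p(\LL)\bigl([X_\Sigma]-[X_{\Sigma'}]\bigr)=0,
\]
where $p(x)=(x-1)^8(x+1)^4(x^2+x+1)^3(x^2+1)(x^2-x+1)$.
\end{lemma}

\begin{proof}
The cover $C_0\to\PP^1$ defines a homomorphism from the Burnside ring to $K_0(\Var_{\C(t)})$. By R\"okaeus's formula \cite{Rok11}, the class of the torus with character lattice $\Z[\Sigma]$ is the value at $\LL$ of a polynomial $\tau_\Sigma$ with coefficients in the Burnside ring. The mark of $\tau_\Sigma$ at a subgroup $G'$ is $\prod_O(x^{|O|}-1)$, where $O$ runs over the orbits of $G'$ on $\Sigma$.

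The marks of $\tau_\Sigma-\tau_{\Sigma'}$ therefore vanish at the proper subgroups. Its mark at $G$ is
\[
(x^{12}-1)(x^3-1)^2(x^2-1)^3-(x^6-1)^3(x^4-1)(x-1)^2=2x\,p(x).
\]
So $\tau_\Sigma-\tau_{\Sigma'}=-x\,p(x)\beta$. The two tori are isomorphic, and hence $\LL\,p(\LL)\beta=0$ in $K_0(\Var_{\C(t)})$.

Multiplying by the class of the generic fibre of $X$ and spreading out, we obtain the desired relation for the parts of $X_\Sigma$ and $X_{\Sigma'}$ over a dense open subset of $\PP^1$. The sets $\Sigma$ and $\Sigma'$ are isomorphic under every cyclic subgroup of $G$. So $C_\Sigma$ and $C_{\Sigma'}$ are isomorphic over an \'etale neighbourhood of each closed point of $\PP^1$. The remaining fibres of $X_\Sigma$ and $X_{\Sigma'}$ are therefore isomorphic, and their classes cancel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K0}]
Let $\cA_m$ be the quotient by $\cB_m$ of the subgroup of $K_0(\Var_\C)$ generated by the smooth projective $m$-folds. Products make $\cA=\bigoplus\cA_m$ a graded ring. We write $\{W\}$ for the class of $W$ in $\cA$, and put $\ell=\{\PP^1\}$. Every rational smooth projective $m$-fold has class $\ell^m$.

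The polynomial $p$ is monic and palindromic of degree $22$. So $p-(1+x+\dots+x^{22})$ is an integral combination of the polynomials
\[
(1+\dots+x^e)(x+\dots+x^{21-e}),\qquad0\leq e\leq10.
\]
These record the change of class under the blow-up of $\PP^{22}$ along a linear subspace. Hence $p(\LL)$ represents $\ell^{22}\in\cA_{22}$.

Since $X$ is stably rational, $[X]-[\PP^d]$ is a multiple of $\LL$ by \cite{LL03}. Lemma~\ref{lem:relation} gives
\[
p(\LL)\bigl([X_\Sigma]-[X_{\Sigma'}]\bigr)\bigl([X]-[\PP^d]\bigr)=0.
\]
By Lemma~\ref{lem:rational}, we have $\{X_\Sigma\}-\{X_{\Sigma'}\}=2(\ell^d-\{X\})$ and $\{X\}\ell^d=\ell^{2d}$. With $W=X^2\times\PP^{22}$ and $m=\dim W$, we conclude that
\begin{equation}\label{eq:torsion}
2\bigl(\{W\}-\ell^m\bigr)=0.
\end{equation}

This means that there are birational smooth projective schemes $S$ and $S'$, of pure dimension $m$, such that
\[
[W\sqcup W\sqcup S]=[\PP^m\sqcup\PP^m\sqcup S'].
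\]
The Hilbert square of a smooth projective scheme $Z$ of pure dimension $m$ is smooth and projective. Its class is $[\operatorname{Sym}^2Z]+([\PP^{m-1}]-1)[Z]$, which depends only on $[Z]$ and $m$. Moreover,
\[
\{(W\sqcup W\sqcup S)^{[2]}\}=2\{W^{[2]}\}+\{W\}^2+2\{W\}\{S\}+\{S^{[2]}\}.
\]
Since $S^{[2]}$ and $S'^{[2]}$ are birational, comparing the two Hilbert squares shows that $\{W\}^2-\ell^{2m}\in2\cA_{2m}$. By \eqref{eq:torsion} and the relation $\{W\}\ell^m=\ell^{2m}$, we get
\[
0=\bigl(\{W\}^2-\ell^{2m}\bigr)\bigl(\{W\}-\ell^m\bigr)=\{W\}^3-\ell^{3m}.
\]
The variety $W^3$ is birational to $X^6\times\PP^{66}$.
\end{proof}

\section{Proof of Main Theorem}

It remains to turn a congruence modulo $\cB_n$ into an equality.

\begin{lemma}\label{lem:realise}
Let $W$ and $W'$ be smooth connected projective unirational $n$-folds with $[W]-[W']\in\cB_n$. Then there are sequences of blow-ups with smooth centres $Y\to W$ and $Y'\to W'$ such that $[Y]=[Y']$.
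\end{lemma}

\begin{proof}
For a smooth connected projective variety $Z$ of dimension $e\leq n-2$, put
\[
\operatorname{bl}(Z)=[Z](\LL+\dots+\LL^{n-e-1}).
\]
This is the change in the class of a smooth $n$-fold under a blow-up with centre $Z$. Let $\cB^e$ be the group generated by the $\operatorname{bl}(Z)$ with $\dim Z\leq e$, so that $\cB^{-1}=0$. By weak factorisation \cite{AKMW02}, we have $\cB_n\subset\cB^{n-2}$.

If $\widetilde Z\to Z$ is a blow-up with smooth centre $Z_0$ and exceptional divisor $E$, a direct computation gives
\[
\operatorname{bl}(\widetilde Z)-\operatorname{bl}(Z)=\operatorname{bl}(E)-\operatorname{bl}(Z_0).
\]
So $\operatorname{bl}(Z)$ modulo $\cB^{e-1}$ depends only on the birational type of $Z$.

Every such $Z$ is birational to a subvariety of $W$. Indeed, it is birational to a subvariety of $\PP^n$. Since $\operatorname{PGL}_{n+1}$ acts doubly transitively, a general translate of this subvariety is mapped birationally onto its image by a fixed dominant map $\PP^n\dashrightarrow W$. Resolve the image by blowing up smooth centres of dimension less than $e$, and then blow up its strict transform. This adds $\operatorname{bl}(Z)$ to $[W]$ modulo $\cB^{e-1}$. The same applies to $W'$.

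If $[W]-[W']\in\cB^e$, we can in this way cancel the negative terms of dimension $e$ by blowing up $W$, and the positive ones by blowing up $W'$. The new difference lies in $\cB^{e-1}$. The lemma follows by descending induction on $e$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
By Proposition~\ref{prop:lattice} and Theorem~\ref{thm:irr}, we can choose $X$ in Construction~\ref{cons:X} so that $X^6\times\PP^{66+r}$ is not rational. By Lemma~\ref{lem:rational} and Proposition~\ref{prop:K0}, Lemma~\ref{lem:realise} applies to $W=X^6\times\PP^{66}$ and $W'=\PP^{6d+66}$. It gives smooth connected projective varieties $Y$ and $Y'$ with $[Y]=[Y']$. The variety $Y'$ is rational, while $Y\times\PP^r$ is birational to $X^6\times\PP^{66+r}$ and is not rational.
\end{proof}

\end{document}
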